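\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\La}{\Lambda}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\bsm}{\left(\begin{smallmatrix}}
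\newcommand{\esm}{\end{smallmatrix}\right)}

\begin{document}
\title{Uniqueness of surfaces with infinite cyclic knot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a simply-connected $4$-manifold with boundary $S^3$, a locally flat oriented surface with knot group $\Z$ is determined up to isotopy by its boundary knot and its genus, unless that genus is minimal.
In a closed simply-connected $4$-manifold every such surface is unknotted, with the exception of spheres in definite manifolds with $b_2 \geq 2$, of which there are infinitely many.
The main tool is a cancellation theorem for Hermitian forms over $\Z[t^{\pm 1}]$ that needs only one hyperbolic plane.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{$\Z$-surface} in a simply-connected topological $4$-manifold is a compact, connected, oriented, locally flat surface whose complement has infinite cyclic fundamental group.
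Conway and Powell \cite{CP} reduced the isotopy problem for $\Z$-surfaces to a question about the equivariant intersection forms of their exteriors.
They answered this question in genus $g\geq 3$ for surfaces in $S^4$, and for surfaces in $D^4$ bounded by an Alexander polynomial one knot.
Conway \cite{Conway} recently did the same for $g=1,2$.

We remove the restrictions on the $4$-manifold and on the knot: there is only one $\Z$-surface in each genus above the minimal one.
For closed surfaces we also determine exactly when uniqueness holds in the minimal genus, which is zero.

\subsection{Closed surfaces in simply-connected \texorpdfstring{$4$}{4}-manifolds}

A closed surface in a $4$-manifold $X$ is \emph{unknotted} if it is isotopic to a standard surface in a $4$-ball in $X$.

\begin{theorem}\label{thm:Closed}
Let $X$ be a closed, simply-connected, oriented $4$-manifold and let $g\geq 0$.
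\begin{enumerate}
\item If $g\geq 1$, or $X$ is indefinite, or $b_2(X)\leq 1$, then every genus $g$ $\Z$-surface in $X$ is unknotted.
\item If $X$ is definite and $b_2(X)\geq 2$, then $X$ contains infinitely many pairwise inequivalent $\Z$-spheres.
\end{enumerate}
\end{theorem}

For $X=S^4$ this is the topological unknotting theorem.
It is due to Freedman and Quinn for $g=0$ \cite[Theorem~11.7A]{FQ}, to Conway and Powell for $g\geq 3$ \cite[Theorem~1.1]{CP}, and to Conway for $g=1,2$ \cite[Theorem~1.1]{Conway}; see \cite[Section~1.1]{CP} for a discussion of an earlier claim by Hillman and Kawauchi \cite{HK}.
Sunukjian \cite[Theorem~7.2]{Sunukjian} treated manifolds with $b_2(X)\geq|\sigma(X)|+6$.\footnote{This is the bound recorded in \cite[Remark~1.13]{CP}, while \cite[Remark~1.5]{CP} quotes it with $2$ in place of $6$. Neither version covers definite manifolds, and we use neither.}
In the discussion following \cite[Question~1]{CPP}, Conway, Piccirillo, and Powell raise the possibility that every $X$ contains just one $\Z$-surface of each genus, up to equivalence.
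Theorem~\ref{thm:Closed} decides this for every pair $(X,g)$.

\subsection{Surfaces with boundary a knot}

Let $N=X\sm\mathring{D}^4$, and let $K\subseteq S^3=\partial N$ be an oriented knot.
Write $g_\Z(K;N)$ for the least genus of a $\Z$-surface in $N$ with boundary $K$.
Such surfaces exist, since one can push a Seifert surface into $N$.
A \emph{stabilisation} of a surface is its connected sum with the unknotted torus in $S^4$.
The following is our main result.

\begin{theorem}\label{thm:Main}
Let $X$ be a closed, simply-connected, oriented $4$-manifold, let $N=X\sm\mathring{D}^4$, and let $K\subseteq\partial N$ be any knot.
If $g>g_\Z(K;N)$, then any two genus $g$ $\Z$-surfaces in $N$ with boundary $K$ are isotopic rel.\ boundary.

In particular, any two $\Z$-surfaces in $N$ with the same genus and boundary become isotopic rel.\ boundary after one stabilisation.
\end{theorem}

That some number of stabilisations suffices is a theorem of Baykur and Sunukjian \cite{BS}, adapted to this setting in \cite[Theorem~A.1]{CP}, and our proof starts from that result.
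The range of genera in Theorem~\ref{thm:Main} cannot be enlarged, as the second item of the next theorem shows.
The surfaces of genus $g_\Z(K;N)$ are classified in terms of algebraic invariants in \cite[Theorem~1.7]{CPP}.

\begin{theorem}\label{thm:AlexanderOne}
Let $N=X\sm\mathring{D}^4$ and let $K\subseteq\partial N$ have Alexander polynomial one.
\begin{enumerate}
\item If $g\geq 1$, or $X$ is indefinite, or $b_2(X)\leq 1$, then any two genus $g$ $\Z$-surfaces in $N$ with boundary $K$ are isotopic rel.\ boundary.
\item If $X$ is definite and $b_2(X)\geq 2$, then $K$ bounds infinitely many pairwise inequivalent $\Z$-discs in $N$.
\end{enumerate}
\end{theorem}

The case $N=D^4$ is \cite[Theorem~1.2]{CP} together with \cite[Theorem~1.3]{Conway}.

\subsection{Application to pushed-in Seifert surfaces}

Write $\deg\Delta_K$ for the breadth of the Alexander polynomial, which is at most twice the Seifert genus.
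By work of Feller and Lewark \cite{Feller,FL}, we have $2g_\Z(K;D^4)\leq\deg\Delta_K$.
Theorem~\ref{thm:Main} therefore gives the following.

\begin{corollary}\label{cor:Seifert}
If $2g>\deg\Delta_K$, then any two genus $g$ $\Z$-surfaces in $D^4$ with boundary $K$ are isotopic rel.\ boundary.
In particular, two Seifert surfaces for $K$ of the same non-minimal genus become isotopic rel.\ boundary when pushed into $D^4$.
\end{corollary}

Hayden, Kim, Miller, Park, and Sundberg \cite{HKMPS} found minimal genus Seifert surfaces that are not topologically isotopic in $D^4$, answering a question of Livingston.
By Corollary~\ref{cor:Seifert}, such examples occur only in minimal genus.

\subsection{Results on \texorpdfstring{$4$}{4}-manifolds with infinite cyclic fundamental group}

Say that a closed $4$-manifold \emph{splits} if it is homeomorphic to $(S^1\times S^3)\# X$ with $X$ simply-connected.

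\begin{theorem}\label{thm:Splitting}
Let $Q$ be a unimodular symmetric form over $\Z$.
If $Q$ is indefinite or has rank at most one, then every closed, oriented $4$-manifold with fundamental group $\Z$ and intersection form $Q$ splits.
For every other $Q$, infinitely many such manifolds do not split.
\end{theorem}

Hambleton and Teichner \cite{HT} proved splitting when $b_2-|\sigma|\geq 6$, and gave a definite example of rank four that does not split; further examples appear in \cite{FHMT}.
Splitting in the indefinite case was claimed by Kawauchi \cite{Kawauchi}, and \cite[Section~1.1]{CP} explains why a separate proof has been sought.
Our proof uses \cite{HT} and is independent of \cite{Kawauchi}.
For manifolds with boundary we obtain the following.

\begin{theorem}\label{thm:OneSummand}
Let $W_0,W_1$ be compact, oriented $4$-manifolds with $\pi_1(W_i)=\Z$.
Suppose that each $\partial W_i$ is connected, that $\pi_1(\partial W_i)\to\Z$ is onto, and that the resulting Alexander module of $\partial W_i$ is torsion.
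Let $f\colon\partial W_0\to\partial W_1$ be an orientation-preserving homeomorphism that commutes with the maps to $\Z$.
If $f$ extends to a homeomorphism $W_0\#n(S^2\times S^2)\to W_1\#n(S^2\times S^2)$ for some $n$, then it does so for $n=1$.
\end{theorem}

\subsection{The cancellation theorem}

Set $\La:=\Z[t^{\pm1}]$.
For $\theta\in\{1,1-t\}$, consider the Hermitian form
\[
\cH(\theta):=\left(\La^2,\begin{pmatrix}0&\theta\\ \ol\theta&0\end{pmatrix}\right).
\]
Taking a connected sum with $S^2\times S^2$ adds $\cH(1)$ to the equivariant intersection form of a $4$-manifold.
Stabilising a $\Z$-surface adds $\cH(1-t)$ to that of its exterior.

In Definition~\ref{def:Discriminant} we associate to a nondegenerate Hermitian form $M$ a module $\cD(M)$, depending on $\theta$, such that $\cD(M\oplus\cH(\theta))=\cD(M)$.
For $\theta=1$ it is the cokernel of the adjoint of the form.
For $\theta=1-t$ and the exterior of a $\Z$-surface, it is the direct sum of $H_2(N)$ and the Alexander module of $K$.
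These are the two modules that one must control in order to construct an isotopy.

\begin{theorem}\label{thm:Cancellation}
Let $\theta\in\{1,1-t\}$, let $M_0$ and $M_1$ be nondegenerate Hermitian forms over $\La$, and let
\[F\colon M_0\oplus\cH(\theta)^{\oplus n}\xrightarrow{\cong}M_1\oplus\cH(\theta)^{\oplus n}\]
be an isometry.
If $M_1$ has an orthogonal summand isometric to $\cH(\theta)$, then there is an isometry $F'\colon M_0\to M_1$ with $\cD(F')=\cD(F)$.
\end{theorem}

The cancellation theorem of Bass \cite{BassUnitary}, as used in \cite{HT} and \cite[Proposition~7.3]{CP}, asks for three hyperbolic planes.
Conway observed that for $(-t)$-quadratic forms, which correspond to $\theta=1-t$, further results of Bass reduce this to two \cite[Theorem~1.6]{Conway}.
He also proved a result on forms of rank two which gives cancellation for $M_1=\cH(1-t)$ itself \cite[Theorem~1.7]{Conway}.

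Our proof is modelled on Eichler's criterion for integral lattices that contain two hyperbolic planes \cite{Eichler}.
The main step is to show that for each unimodular vector $w\in\cH(\theta)^{\oplus2}$ there is an isotropic vector $z$ with $\lambda(z,w)=\theta$.
General position arguments do not produce $z$ directly, because $\La$ has dimension two.
We therefore use them only modulo $d=\lambda(w,w)$, where the dimension is at most one.
Once $w$ is in a standard form modulo $d$, the vector $z$ is given by the formula $z=\theta(w-\sigma w)/d$, for a certain antilinear map $\sigma$.

\subsection*{Organisation}
Section~\ref{sec:Forms} sets up the algebra.
Section~\ref{sec:RankTwo} deals with forms of rank two, and Section~\ref{sec:Cancellation} contains the proof of Theorem~\ref{thm:Cancellation}.
In Section~\ref{sec:Nonsingular} we study nonsingular forms and prove Theorems~\ref{thm:Splitting} and~\ref{thm:OneSummand}.
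In Section~\ref{sec:Surfaces} we prove Theorems~\ref{thm:Closed}, \ref{thm:Main}, and~\ref{thm:AlexanderOne}.

\subsection*{Conventions}
\begin{enumerate}
\item Manifolds are topological and submanifolds are locally flat. An isotopy is a topological ambient isotopy. Two surfaces are \emph{equivalent} if they are related by a homeomorphism of pairs that preserves both orientations.
\item The involution $u\mapsto\ol u$ on $\La$ is given by $t\mapsto t^{-1}$. We set $x:=t+t^{-1}$, $\delta:=t-t^{-1}$, $R:=\Z[x]$, and $\Tr(u):=u+\ol u$.
\item A \emph{form} is a finitely generated free $\La$-module $M$ with a nondegenerate Hermitian pairing, always denoted $\lambda$, which is linear in the first variable and antilinear in the second. Direct sums of forms are orthogonal.
\item A vector $y$ is \emph{isotropic} if $\lambda(y,y)=0$, and \emph{unimodular} if its coordinates in a basis generate the unit ideal.
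\item We write $V(u_1,\dots,u_k)$ for the set of maximal ideals of $\La$ that contain $u_1,\dots,u_k$.
\end{enumerate}

\section{Hermitian forms and Eichler transformations}\label{sec:Forms}

Subsection~\ref{sub:Ring} records the properties of $\La$ that we need.
Subsection~\ref{sub:Discriminant} defines $\cD(M)$, and Subsection~\ref{sub:Eichler} describes a supply of isometries that act trivially on it.

\subsection{The ring \texorpdfstring{$\La$}{Lambda}}\label{sub:Ring}

The fixed ring of the involution is $R$.
We have $\La=R\oplus Rt$ with $t^2=xt-1$, and $\Tr(\La)$ is the ideal $(2,x)$ of $R$.
Both $R$ and $\La$ are unique factorisation domains and Jacobson rings, of Krull dimension and global dimension two.
In particular $V(a,b)$ is finite if $a$ and $b$ have no common prime factor.
Finitely generated projective modules over $R$ are free \cite{Seshadri}, and the same holds over $\La$ \cite[Chapter~V, Corollary~4.12]{Lam}.
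The units of $\La$ are the elements $u=\pm t^k$.
They satisfy $u\ol u=1$, so a form has a well-defined determinant in $R$.

\begin{lemma}\label{lem:Avoid}
Let $a,b\in\La$ and let $\cZ$ be a finite set of maximal ideals of $\La$.
There is an $r\in R$ such that $a+rb\notin\fn$ for every $\fn\in\cZ\sm V(a,b)$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem in $R$, we may assume that all the ideals in $\cZ$ lie over a single maximal ideal $\fm\subseteq R$.
Each $\fn\in\cZ\sm V(a,b)$ excludes at most one value of $r$ in the field $k=R/\fm$.
The ideals over $\fm$ correspond to the distinct irreducible factors of $T^2-xT+1$ in $k[T]$.
If there is one such factor, we are done since $|k|\geq2$.
If there are two, then $k$ contains two distinct nonzero roots, so $|k|\geq 3$.
\end{proof}

\subsection{The discriminant module}\label{sub:Discriminant}

Until the end of Section~\ref{sec:Cancellation}, fix $\theta\in\{1,1-t\}$ and write $\cH:=\cH(\theta)$.
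Set $\eta:=\ol\theta/\theta\in\{1,-t^{-1}\}$.
This is a unit, so $\theta\La=\ol\theta\La$.
The standard basis of $\cH$ is $e,f$, and
\[
\lambda(ae+bf,a'e+b'f)=\theta a\ol{b'}+\ol\theta\, b\ol{a'},\qquad \lambda(ae+bf,ae+bf)=\Tr(\theta a\ol b).
\]
The \emph{swap} $e\mapsto\ol\eta f$, $f\mapsto e$ is an isometry of $\cH$.

\begin{definition}\label{def:Discriminant}
For a form $M$, let $M^\vee:=\{y\in M\otimes_\La\Q(t)\mid\lambda(y,M)\subseteq\La\}$, and set
\[
M^-:=M\cap\theta M^\vee,\qquad M^+:=M+\theta M^\vee,\qquad \cD(M):=M^+/M^-.
\]
An isometry $F\colon M_0\to M_1$ induces an isomorphism $\cD(F)\colon\cD(M_0)\to\cD(M_1)$.
A self-isometry $G$ is \emph{inert} if $\cD(G)=\id$.
A \emph{hyperbolic pair} in $M$ is a pair of isotropic vectors $v,v'\in M^-$ with $\lambda(v,v')=\theta$.
\end{definition}

Note that $\lambda(M^+,M^-)\subseteq\theta\La$, and that
\begin{equation}\label{eq:DSplits}
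\cD(M)=M/M^-\oplus\theta M^\vee/M^-.
\end{equation}
Since $\theta\cH^\vee=\cH$, we have $(M\oplus\cH^{\oplus n})^\pm=M^\pm\oplus\cH^{\oplus n}$, and hence $\cD(M\oplus\cH^{\oplus n})=\cD(M)$.
It follows that $\id\oplus\, G$ is inert for every self-isometry $G$ of $\cH^{\oplus n}$.

\subsection{Eichler transformations}\label{sub:Eichler}

To check that a linear map is an isometry, it is enough to check that it preserves $\lambda(y,y)$ for all $y$.
Indeed these values determine $\Tr(u\lambda(y,z))$ for all $u\in\La$, and $\delta p=t\Tr(p)-\Tr(t^{-1}p)$ for $p\in\La$.

Let $M=L\oplus\cH$.
Given $z\in L^-$ and $c\in\La$ with $\lambda(z,z)=\Tr(\theta c)$, the associated \emph{Eichler transformation} is
\[
E_{z,c}(m+ae+bf):=(m+bz)+\big(a-\lambda(m,z)/\theta-cb\big)e+bf,\qquad m\in L.
\]

\begin{lemma}\label{lem:Eichler}
Let $M=L\oplus\cH$.
\begin{enumerate}
\item Every Eichler transformation is an inert isometry that fixes $e$.
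\item If $y=m+ae+f\in M^-$ is isotropic, then some Eichler transformation takes $y$ to $f$.
\item Let $(v,v')$ be a hyperbolic pair with $v=m+ae+bf$, and let $\fp_1,\dots,\fp_k$ be pairwise incomparable prime ideals containing $b$.
Then some Eichler transformation takes $v$ to a vector whose $e$-coordinate lies in none of the $\fp_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $m$ by $m+bz$ adds $\Tr(\lambda(m,z)\ol b)+b\ol b\Tr(\theta c)$ to $\lambda(m,m)$, and the change in $a$ subtracts the same quantity from $\Tr(\theta a\ol b)$.
The map $E_{z,c}$ is bijective because it is unitriangular.
It is inert because, for $m\in L^+$, the vector $bz-(\lambda(m,z)/\theta+cb)e$ lies in $M^-$.
This proves (1).

For (2), we have $m\in L^-$ and $\Tr(\theta a)=-\lambda(m,m)$.
Take $z=-m$ and $c=a+\lambda(m,m)/\theta$.

For (3), write $v'=m'+a'e+b'f$.
Then $m'\in L^-$ and $\lambda(m',m')=-\Tr(\theta a'\ol{b'})$.
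With $\alpha:=\lambda(m,m')/\theta$, the equation $\lambda(v,v')=\theta$ reads $\alpha+a\ol{b'}+\eta b\ol{a'}=1$.
So no $\fp_i$ contains both $a$ and $\alpha$.
Choose $u\in\La$ that lies in precisely those $\fp_i$ that do not contain $a$.
Then $a-u\alpha$ lies in none of the $\fp_i$.
The Eichler transformation with $z=\ol um'$ and $c=-u\ol ua'\ol{b'}$ changes $a$ to $a-u\alpha-cb$, and $b\in\fp_i$ for each $i$.
\end{proof}

\section{Forms of rank two}\label{sec:RankTwo}

In this section we find isotropic vectors in forms of rank two.
For $\theta=1-t$ the next proposition is equivalent to Conway's theorem \cite[Theorem~1.7]{Conway}.
His proof also goes through the fixed points of an antilinear involution and the fact that they form a free $R$-module.
We need the case $\theta=1$ as well, so we give an argument that covers both.

\begin{proposition}\label{prop:RankTwo}
Let $P$ be a form of rank two with $\lambda(P,P)\subseteq\theta\La$ and determinant $-\theta\ol\theta$.
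Then $P$ contains a unimodular isotropic vector.
\end{proposition}

\begin{proof}
Identify $P$ with $\La^2$ and write $\lambda(y,z)=\theta\,y^TA\ol z$.
Then $\det A=-\eta$ and $\ol A=\ol\eta A^T$.
Let $J=\bsm0&1\\-1&0\esm$ and define an antilinear map $\tau\colon P\to P$ by $\tau z:=J^{-1}A\ol z$.
We have
\begin{equation}\label{eq:tau}
\lambda(y,z)=\theta\det(y,\tau z),
\end{equation}
and $\tau$ is an involution because
\[
J^{-1}AJ^{-1}\ol A=\ol\eta\,J^{-1}(AJ^{-1}A^T)=\ol\eta\det(A)J^{-2}=\id.
\]
We may multiply $\tau$ by a unit of $\La$: it remains an involution, and \eqref{eq:tau} remains true up to a unit.
Vectors fixed by $\tau$ are isotropic, so we look for a unimodular fixed vector.
For $y\in P$ and $s=\pm1$, write $y(s)\in\Z^2$ for the value of $y$ at $t=s$.

\smallskip\noindent\emph{Step 1: after multiplying $\tau$ by a unit, there is a fixed vector $y$ with $y(-1)$ primitive.}
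The integral matrix $A(-1)$ is symmetric with determinant $-1$, so it has a primitive isotropic vector $z\in\Z^2\subseteq P$.
The element $\lambda(z,z)\in R$ vanishes at $t=-1$, so it is divisible by $x+2=t^{-1}(1+t)^2$.
By \eqref{eq:tau}, so is $\det(z,\tau z)$.
Since $z$ and $\tau z$ are unimodular, it follows that $\tau z\equiv uz$ modulo $(1+t)^2$, where $u$ is a unit of $\La/(1+t)^2$.
The units of this ring are the classes of $\pm(1-k(1+t))\equiv\pm(-t)^k$.
After rescaling $\tau$, we therefore have $\tau z=z+(x+2)z'$ for some $z'\in P$.
Applying $\tau$ to this equation gives $\tau z'=-z'$.
Now $y:=z+(1+t)z'$ satisfies
\[\tau y=z+(x+2)z'-(1+t^{-1})z'=y.\]

\smallskip\noindent\emph{Step 2: the module of fixed vectors.}
The fixed set $P^\tau$ is the kernel of an endomorphism of a finitely generated free $R$-module.
As $R$ has global dimension two, $P^\tau$ is projective and hence free.
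Over $\Q(x)$, multiplication by $\delta$ interchanges the two eigenspaces of $\tau$, so $P^\tau$ has rank two.
For $p\in P$ we have
\begin{equation}\label{eq:Descent}
\delta p=t\,(p+\tau p)-\big(t^{-1}p+\tau(t^{-1}p)\big)\in\La\cdot P^\tau.
\end{equation}
For $s=\pm1$, the map $\tau$ induces a linear involution $\tau_s$ of $P/(t-s)P=\Z^2$.
Its fixed subgroup $L_s$ is a direct summand of $\Z^2$.
Let $\varphi_s\colon P^\tau\to L_s$ be evaluation at $t=s$.
The image of $\varphi_s$ contains $2L_s$, as one sees from the vectors $p+\tau p$.
It also contains $y(s)$, which is nonzero modulo $2$ because $y(1)\equiv y(-1)$.

If $s=-1$, or if $s=1$ and $\theta=1$, then $A(s)=\pm J\tau_s$ is symmetric, so $\tau_s\neq\id$.
In these cases $L_s\cong\Z$ and $\varphi_s$ is onto.
If $s=1$ and $\theta=1-t$, then $A(1)$ is skew-symmetric, so $\tau_1=\pm\id$.
Since $\tau_1$ fixes $y(1)$, in this case $L_1=\Z^2$.

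\smallskip\noindent\emph{Step 3: choosing a basis.}
There is a basis $w_1,w_2$ of $P^\tau$ with $\varphi_{-1}(w_1)=1$ and $\varphi_{-1}(w_2)=0$.
When $\theta=1$, we claim that it can be chosen with $\varphi_1(w_1)=\pm1$ as well.
Set $\alpha:=\varphi_1(w_1)$ and $\gamma:=\varphi_1(w_2)$.
These integers are coprime, and $\alpha$ is odd because $w_1(1)\equiv w_1(-1)$ modulo $2$.
For $k\in\Z$, the substitutions
\[w_1\mapsto w_1+kw_2\qquad\text{and}\qquad w_2\mapsto w_2+k(x+2)w_1\]
preserve the values of $\varphi_{-1}$, and change $\alpha$ by $k\gamma$ and $\gamma$ by $4k\alpha$ respectively.
Choose the basis with $|\alpha|$ minimal, and then arrange that $|\gamma|\leq2|\alpha|$.
If $\gamma\neq0$, minimality gives $|\alpha|\leq|\gamma|/2$.
So $\gamma\in\{0,\pm2\alpha\}$, and $\alpha=\pm1$ by coprimality.

\smallskip\noindent\emph{Step 4: the vector $w_1$ is unimodular.}
Let $\fn\subseteq\La$ be a maximal ideal.
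We show that $w_1\notin\fn P$.
If $\delta\notin\fn$, then by \eqref{eq:Descent} the vectors $w_1,w_2$ span the two-dimensional vector space $P/\fn P$, so $w_1$ is nonzero there.
If $t+1\in\fn$, or if $t-1\in\fn$ and $\theta=1$, then the claim holds because $w_1(-1)$, respectively $w_1(1)$, is primitive.
In the remaining case $\theta=1-t$, $t-1\in\fn$, and $2\notin\fn$.
The image of $\varphi_1$ then contains $2\Z^2$, so $w_1,w_2$ again span $P/\fn P$.
\end{proof}

\begin{corollary}\label{cor:RankTwo}
Let $P$ be as in Proposition~\ref{prop:RankTwo}.
\begin{enumerate}
\item If $\lambda(y,y)\in\Tr(\theta\La)$ for all $y\in P$, then $P\cong\cH$.
\item If $\theta=1$, then $P$ is isometric to $\bsm0&1\\1&0\esm$ or to $\bsm0&1\\1&1\esm$.
\end{enumerate}
Moreover, every unimodular isotropic vector in $\cH\oplus\cH$ is the first member of a hyperbolic pair, and any two such vectors are related by an isometry of $\cH\oplus\cH$.
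\end{corollary}

\begin{proof}
Let $v\in P$ be unimodular and isotropic.
The pairing $\lambda/\theta$ is nonsingular, so there is a $v'$ with $\lambda(v,v')=\theta$.
Comparing determinants shows that $v,v'$ is a basis.
Replacing $v'$ by $v'-cv$ subtracts $\Tr(\theta c)$ from $\lambda(v',v')$.
This gives (1), and it gives (2) because $R/\Tr(\La)=\Z/2$.

In $\cH\oplus\cH$ we have $\lambda(y,y)\in\Tr(\theta\La)$ for all $y$, so the same argument completes a unimodular isotropic vector to a hyperbolic pair.
The span of this pair is an orthogonal summand isometric to $\cH$.
Its complement is projective, hence free, and has rank two and determinant $-\theta\ol\theta$.
By (1) the complement is isometric to $\cH$, which proves the last assertion.
\end{proof}

\section{Cancellation}\label{sec:Cancellation}

Subsection~\ref{sub:Dual} contains the main algebraic step, which concerns a single vector in $\cH\oplus\cH$.
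In Subsection~\ref{sub:Transitivity} we deduce Theorem~\ref{thm:Cancellation}.

\subsection{Isotropic duals}\label{sub:Dual}

We write vectors in $\cH\oplus\cH$ as $w=a_1e_1+b_1f_1+a_2e_2+b_2f_2$, so that
\[\lambda(w,w)=\Tr\big(\theta(a_1\ol{b_1}+a_2\ol{b_2})\big).\]
Set $\rho:=\delta/\theta$, which is $t-t^{-1}$ or $-(1+t^{-1})$.
The ideal $\rho\La$ is invariant under the involution.
On $\La/\rho$ the involution is trivial and $\eta=1$.
For $r\in R$, $u\in\La$, and $\{i,j\}=\{1,2\}$, we define the following \emph{moves}, each of which fixes the coordinates that are not listed:
\[
\begin{array}{lll}
\mathsf{A}_i(r)\colon & a_i\mapsto a_i+r\rho\, b_i; &\\[2pt]
\mathsf{B}_i(r)\colon & b_i\mapsto b_i+r\ol\rho\, a_i; &\\[2pt]
\mathsf{C}_i(u)\colon & a_i\mapsto a_i+ua_j, & b_j\mapsto b_j-\ol ub_i;\\[2pt]
\mathsf{S}(u)\colon & a_1\mapsto a_1+ub_2, & a_2\mapsto a_2-\eta\ol ub_1;\\[2pt]
\mathsf{T}(u)\colon & b_1\mapsto b_1+ua_2, & b_2\mapsto b_2-\ol\eta\,\ol ua_1.
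\end{array}
\]
Using $\Tr(\theta\rho)=0$ and $\theta\eta=\ol\theta$, one checks that each move preserves $\lambda(w,w)$ and so is an isometry.

\begin{lemma}\label{lem:ModD}
Let $w\in\cH\oplus\cH$ be unimodular and let $d\in R$ be nonzero.
After a sequence of moves, $b_1\equiv1$ and $a_2\equiv b_2\equiv0$ modulo $d$.
\end{lemma}

\begin{proof}
Throughout the proof, $a_i$ and $b_i$ denote the coordinates of $w$ after the moves made so far.

\smallskip\noindent\emph{Step 1: we make $a_2$ a unit modulo $\rho$.}
Modulo $\rho$, the moves $\mathsf C_1,\mathsf C_2,\mathsf S,\mathsf T$ act on the matrix
\[Y=\begin{pmatrix}a_2&b_1\\a_1&-b_2\end{pmatrix}\]
as the four kinds of elementary row and column operations.
The entries of the integral matrix $Y(-1)$ generate $\Z$, so moves with $u\in\Z$ make it diagonal with top left entry $\pm1$.
If $\theta=1-t$ this completes the step.

If $\theta=1$, we continue using moves with $u\in(1+t)\Z$.
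These fix $Y(-1)$ and act on $Y(1)=\bsm\alpha&\beta\\ \gamma&\zeta\esm$ by elementary operations with even multipliers.
Since $Y(1)\equiv Y(-1)$ modulo $2$, the entry $\alpha$ is odd while $\beta$ and $\gamma$ are even.
Make $|\alpha|$ as small as possible.
Reducing $\gamma$ modulo $2\alpha$ gives $|\gamma|<|\alpha|$, the inequality being strict by parity.
If the new $\gamma$ were nonzero, reducing $\alpha$ modulo $2\gamma$ would decrease $|\alpha|$.
Hence $2\alpha$ divides $\gamma$ whenever $|\alpha|$ is minimal, and similarly it divides $\beta$.
We can thus arrange that $\beta=\gamma=0$.
Adding twice the second column to the first now shows that $\alpha$ divides $\zeta$.
The entries generate $\Z$, so $\alpha=\pm1$.
Thus $a_2(1)$ and $a_2(-1)$ are both units, and $a_2$ lies in no maximal ideal containing $\rho$.

\smallskip\noindent\emph{Step 2: we arrange that $(\rho a_1,a_2,d)=\La$.}
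None of the moves in this step changes $a_2$ modulo $\rho$.
For each prime factor of $d$ in $\La$ that does not divide $\rho$, choose a maximal ideal that contains this factor and does not contain $\rho$.
Let $\cZ_0$ be the finite set consisting of these ideals and their conjugates.
Apply three moves
\[\mathsf A_1(r),\qquad \mathsf C_2(r'\rho\ol\rho),\qquad \mathsf A_2(r''),\]
in this order, choosing $r,r',r''\in R$ by Lemma~\ref{lem:Avoid}.
As $w$ is unimodular, after the first move $\cZ_0$ is disjoint from $V(a_1,a_2,b_2)$.
After the second it is disjoint from $V(a_2,b_2)$, and after the third it is disjoint from $V(a_2)$.
So we have achieved
\begin{equation}\label{eq:Generic}
V(a_2)\cap\big(\cZ_0\cup V(\rho)\big)=\emptyset.
\end{equation}
Every prime factor of $d$ lies in some member of $\cZ_0\cup V(\rho)$.
Therefore \eqref{eq:Generic} implies that $a_2$ and $d$ have no common prime factor, so that $V(a_2,d)$ is finite.

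Let $\cZ_1:=V(a_1,a_2,d)$.
This finite set is disjoint from $\cZ_0\cup V(\rho)$, and none of its members contains both $b_1$ and $b_2$.
By the Chinese remainder theorem, there is a $u\in\La$ such that $\ol u$ lies in $\rho\La$ and in each member of $\cZ_0$, while $b_1-\ol ub_2$ lies in no member of $\cZ_1$.
Then $u$ also lies in $\rho\La$ and in each member of $\cZ_0$.
The move $\mathsf C_2(u)$ therefore preserves \eqref{eq:Generic}, and it preserves the ideal $(a_1,a_2)$.
After this move, no member of the finite set $V(a_2,d)$ contains both $a_1$ and $\rho b_1$.
By Lemma~\ref{lem:Avoid}, a move $\mathsf A_1(r)$ gives $(a_1,a_2,d)=\La$.
Since $a_2$ is a unit modulo $\rho$, it follows that $(\rho a_1,a_2,d)=\La$.

\smallskip\noindent\emph{Step 3: we arrange in addition that $R\to\La/(a_2,d)$ is onto.}
Write $a_2=p+qt$ with $p,q\in R$, and let $n:=\rho a_1\cdot\ol{\rho a_1}\in R$.
We claim that $(p,q,n,d)=R$.
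If a maximal ideal of $R$ contained these four elements, then a maximal ideal of $\La$ lying over it would contain $n$.
This ideal or its conjugate would contain $\rho a_1$, and both contain $a_2$ and $d$.
This contradicts Step~2.

The ring $R/(d)$ is Noetherian of dimension at most one.
By Bass's stable range theorem \cite[Chapter~V, Theorem~3.5]{BassK}, there are $r,r'\in R$ with $(p+rn,q+r'n,d)=R$.
Apply $\mathsf C_2(u)$ with $u=(r+r't)\rho\cdot\ol{\rho a_1}$.
This adds $(r+r't)n$ to $a_2$ and preserves the ideal $(\rho a_1,a_2)$.
So we may assume that $(p,q,d)=R$.
In the $R$-basis $1,t$ of $\La$, the $t$-coordinates of $a_2$, $ta_2$, and $td$ are $q$, $p+qx$, and $d$.
These generate $R$, so $R+(a_2,d)=\La$.

\smallskip\noindent\emph{Step 4: conclusion.}
The element $\ol\rho a_1$ is a unit in $\La/(a_2,d)$, and $R$ surjects onto this ring.
Hence there are $r\in R$ and $u\in\La$ with
\[b_1+r\ol\rho a_1+ua_2\equiv1\pmod d.\]
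After the moves $\mathsf B_1(r)$ and $\mathsf T(u)$ we have $b_1\equiv1$.
A move $\mathsf S$ then gives $a_2\equiv0$, and a move $\mathsf C_1$ gives $b_2\equiv0$.
\end{proof}

\begin{proposition}\label{prop:Dual}
For every unimodular $w\in\cH\oplus\cH$ there is an isotropic $z\in\cH\oplus\cH$ with $\lambda(z,w)=\theta$.
Consequently some isometry of $\cH\oplus\cH$ takes $w$ to a vector with $b_1=1$.
\end{proposition}

\begin{proof}
Set $d:=\lambda(w,w)$.
If $d=0$, complete $w$ to a hyperbolic pair $(w,w')$ using Corollary~\ref{cor:RankTwo}, and take $z=\ol\eta w'$.

Suppose that $d\neq0$.
By Lemma~\ref{lem:ModD} we may assume that $b_1\equiv1$ and $a_2\equiv b_2\equiv0$ modulo $d$.
Let $\sigma w$ be the vector with coordinates $-\eta\ol{a_i}$ and $\ol{b_i}$ in place of $a_i$ and $b_i$.
Then
\[
\lambda(w,\sigma w)=\sum_i(\theta-\ol\theta\,\ol\eta)a_ib_i=0,\qquad
\lambda(\sigma w,\sigma w)=-\sum_i\Tr(\ol\theta\,\ol{a_i}b_i)=-d.
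\]
The coordinates of $\theta(w-\sigma w)$ are $\Tr(\theta a_i)$ and $\theta(b_i-\ol{b_i})$, for $i=1,2$.
All four are divisible by $d$.
For three of them this is immediate, since $d=\ol d$.
For the fourth, note that $\Tr(\theta a_1)\equiv\lambda(w,w)=d$ modulo $d$.
Thus
\[z:=\frac{\theta(w-\sigma w)}{d}\]
belongs to $\cH\oplus\cH$.
It satisfies $\lambda(z,w)=\theta$ and $\lambda(z,z)=\theta\ol\theta(d-d)/d^2=0$.

In both cases $z$ is unimodular, because the linear functional $\lambda(-,w)/\theta$ takes it to $1$.
By Corollary~\ref{cor:RankTwo}, an isometry takes $z$ to $e_1$.
The image of $w$ then satisfies $\theta\ol{b_1}=\lambda(z,w)=\theta$.
\end{proof}

\subsection{Transitivity on hyperbolic pairs}\label{sub:Transitivity}

\begin{theorem}\label{thm:Transitive}
For every form $L$, the inert isometries of $M=L\oplus\cH\oplus\cH$ act transitively on the hyperbolic pairs in $M$.
\end{theorem}

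\begin{proof}
Let $(v,v')$ be a hyperbolic pair.
We will move it to $(e_1,f_1)$.
Write $v=m+w$ with $m\in L$ and $w\in\cH\oplus\cH$, and let $a_i,b_i$ be the coordinates of $w$.

First we make $w$ unimodular, using Lemma~\ref{lem:Eichler}(3) up to three times.
If $b_2=0$, apply it to the second copy of $\cH$ and the zero ideal to make $a_2$ nonzero, and then apply the swap.
So we may assume that $b_2\neq0$.
Next apply it to the second copy of $\cH$ and the ideals generated by the prime factors of $b_2$.
Now $a_2$ and $b_2$ have no common prime factor, so $V(b_1,a_2,b_2)$ is finite.
Finally apply it to the first copy of $\cH$ and the ideals in $V(b_1,a_2,b_2)$.
This last transformation fixes $b_1$ and changes $a_2$ and $b_2$ by multiples of $b_1$, so it preserves the ideal $(b_1,a_2,b_2)$.
Afterwards $V(a_1,b_1,a_2,b_2)$ is empty.

By Proposition~\ref{prop:Dual}, an isometry of $\cH\oplus\cH$ now gives $b_1=1$.
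By Lemma~\ref{lem:Eichler}(2) we can then move $v$ to $f_1$, and the swap takes it to $e_1$.
As $\lambda(e_1,v')=\theta$, the $f_1$-coordinate of $v'$ is now $1$.
A second application of Lemma~\ref{lem:Eichler}(2) takes $v'$ to $f_1$ and fixes $e_1$.
All the isometries that we used are inert.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Cancellation}]
By induction it suffices to treat $n=1$.
Let $e,f$ be the basis of the added copy of $\cH$.
Both $(F(e),F(f))$ and $(e,f)$ are hyperbolic pairs in $M_1\oplus\cH$, and by hypothesis this form has $\cH\oplus\cH$ as a summand.
Theorem~\ref{thm:Transitive} provides an inert isometry $G$ with $GF(e)=e$ and $GF(f)=f$.
Then $GF$ restricts to an isometry $F'\colon M_0\to M_1$ of the orthogonal complements, and $\cD(F')=\cD(GF)=\cD(F)$.
\end{proof}

\section{Nonsingular forms and \texorpdfstring{$4$}{4}-manifolds}\label{sec:Nonsingular}

For a form $M$, write $M(1)$ for the integral form obtained by setting $t=1$.
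We say that $M$ is \emph{extended} if it is isometric to $Q\otimes_\Z\La$ for an integral form $Q$, in which case $Q\cong M(1)$.
Subsection~\ref{sub:Extended} determines the unimodular forms $Q$ for which $M(1)\cong Q$ forces a nonsingular form $M$ to be extended.
Subsection~\ref{sub:Manifolds} gives the consequences for $4$-manifolds.

\subsection{Extended and non-extended forms}\label{sub:Extended}

\begin{proposition}\label{prop:Indefinite}
Let $M$ be a nonsingular form.
If $M(1)$ is indefinite or has rank at most one, then $M$ is extended.
\end{proposition}

\begin{proof}
Set $Q:=M(1)$.
The determinant of $M$ is a unit of $R$, so it equals $\det Q=\pm1$.
This settles rank at most one.
In rank two the determinant is $-1$, and Corollary~\ref{cor:RankTwo}(2) applies.

In rank at least three, $Q$ has a hyperbolic plane as a summand, by the classification of indefinite unimodular forms \cite[Chapter~II]{MH}.
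Hambleton and Teichner proved that a nonsingular form over $\La$ is extended if its rank exceeds the absolute value of its signature by at least six \cite[Theorem~2]{HT}.
Hence $M\oplus\cH(1)^{\oplus3}\cong(Q\otimes\La)\oplus\cH(1)^{\oplus3}$.
Theorem~\ref{thm:Cancellation} with $\theta=1$ gives $M\cong Q\otimes\La$.
\end{proof}

The construction in the next proof is a version over $\La$ of Kneser's neighbouring lattices \cite{Kneser}.

\begin{proposition}\label{prop:Definite}
Let $Q$ be a definite unimodular form over $\Z$ of rank $n\geq2$.
There are infinitely many isometry classes of nonsingular forms $M$ with $M(1)\cong Q$.
\end{proposition}

\begin{proof}
We may assume that $Q$ is positive definite.
Write $\Gamma$ for the underlying lattice and $y\cdot z$ for the pairing.
There is a primitive $v_1\in\Gamma$ such that $25$ divides $v_1\cdot v_1$.
For $n=2$ the lattice is standard and we take $v_1=(3,4)$.
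For $n\geq3$, the form is isotropic modulo $5$.
Lift an isotropic vector modulo $25$ by Hensel's lemma, and divide it by the greatest common divisor of its coordinates.
Extend $v_1$ to a basis $v_1,\dots,v_n$.
After changing the basis of the span of $v_2,\dots,v_n$, we have $v_1\cdot v_j=0$ for $j\geq3$.

For $k\geq1$, let $c:=\sum_{i=1}^k(t^{5^i}-t^{-5^i})$, so that $\ol c=-c$ and $c(1)=0$.
Extend the pairing to a Hermitian pairing $\lambda$ on $\Gamma\otimes\Q[t^{\pm1}]$, and let $M_k$ be the $\La$-span of
\[v_1,\quad v_2':=v_2+\tfrac{c}{5}v_1,\quad v_3,\ \dots,\ v_n.\]
The only entries of the Gram matrix that differ from those of $Q$ are
\[
\lambda(v_2',v_1)=v_2\cdot v_1+\tfrac{c}{5}\,v_1\cdot v_1,\qquad
\lambda(v_2',v_2')=v_2\cdot v_2+\tfrac{c\ol c}{25}\,v_1\cdot v_1,
\]
and the conjugate of the first.
These lie in $\La$.
The change of basis has determinant one and is the identity at $t=1$, so $M_k$ is nonsingular and $M_k(1)\cong Q$.

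Let $\|y\|^2$ denote the constant coefficient of $\lambda(y,y)$.
Define $\beta(M_k)$ to be the minimum, over all bases of $M_k$, of the largest value of $\|y\|^2$ on the basis.
This is a finite isometry invariant, so it suffices to show that $\beta(M_k)\to\infty$.

Every basis of $M_k$ contains a vector $y$ whose $v_2'$-coordinate $b$ is nonzero modulo $5$.
Write $y=\sum_it^iy_i$ with $y_i\in\frac15\Gamma$.
Then $\|y\|^2=\sum_iy_i\cdot y_i$, and each nonzero $y_i$ contributes at least $1/25$.
Let $\ell$ and $\ell'$ be the numbers of coefficients of $b$ and of $bc$ that are nonzero modulo $5$.
The $v_2$-coordinate of $y$ is $b$, and its $v_1$-coordinate is $bc/5$ modulo $\La$.
So at least $\max(\ell,\ell')$ of the $y_i$ are nonzero.

The set of exponents of $c$ is $S=\{\pm5^i\mid1\leq i\leq k\}$.
Expansions in base $5$ with digits between $-2$ and $2$ are unique.
So a nonzero integer is a sum of two elements of $S$ in at most one way, up to order, and two distinct translates of $S$ have at most two elements in common.
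Modulo $5$, the polynomial $bc$ is a sum of $\ell$ polynomials supported on distinct translates of $S$.
At least $2k-2(\ell-1)$ terms of the first of these meet none of the others, so $\ell'+2\ell>2k$.
Therefore $\max(\ell,\ell')>2k/3$, and $\beta(M_k)>2k/75$.
\end{proof}

\begin{remark}
For the standard form of rank two, with $v_1=(3,4)$ and $v_2=(1,1)$, the form $M_k$ has matrix $\bsm25&7-5c\\7+5c&2-c^2\esm$.
\end{remark}

\subsection{Manifolds with infinite cyclic fundamental group}\label{sub:Manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:Splitting}]
Closed, oriented $4$-manifolds with fundamental group $\Z$ are classified by the equivariant intersection form and the Kirby-Siebenmann invariant, and every nonsingular form is realised \cite[Theorem~10.7A]{FQ}, \cite{SW}.
Let $W$ be such a manifold, with integral intersection form $Q$.
By Freedman's classification there is a closed, simply-connected $X$ with form $Q$ and $\ks(X)=\ks(W)$; when $Q$ is even, both manifolds are spin and both invariants are determined by the signature.
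It follows that $W$ splits if and only if its equivariant form is extended.
Now apply Propositions~\ref{prop:Indefinite} and~\ref{prop:Definite}.
In the second case, note that changing the generator of $\Z$ identifies isometry classes of forms at most in pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OneSummand}]
We may assume that $n\geq1$.
Let $M_i$ be the equivariant intersection form of $W_i\#(S^2\times S^2)$, and take $\theta=1$.
Then $\cD(M_i)=M_i^\vee/M_i$ is identified with $H_1(\partial W_i;\La)$ \cite[Remark~3.3]{CP}.
For manifolds as in the statement with equal Kirby-Siebenmann invariants, \cite[Theorem~1.10]{CP} says that $f$ extends to a homeomorphism inducing a given isometry $F$ if and only if $\cD(F)=f_*$.
The given homeomorphism thus shows that $\ks(W_0)=\ks(W_1)$, and it provides an isometry $F\colon M_0\oplus\cH(1)^{\oplus(n-1)}\to M_1\oplus\cH(1)^{\oplus(n-1)}$ with $\cD(F)=f_*$.
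Since $M_1$ has $\cH(1)$ as a summand, Theorem~\ref{thm:Cancellation} gives an isometry $F'\colon M_0\to M_1$ with $\cD(F')=f_*$.
A second application of \cite[Theorem~1.10]{CP} completes the proof.
\end{proof}

\section{Surfaces in simply-connected \texorpdfstring{$4$}{4}-manifolds}\label{sec:Surfaces}

In this section $\theta=1-t$ and $\cH=\cH(1-t)$.
Subsection~\ref{sub:Exteriors} computes the discriminant module of a surface exterior and restates the known isotopy criterion in terms of it.
Subsections~\ref{sub:Boundary} and~\ref{sub:Closed} treat surfaces with boundary and closed surfaces respectively.

\subsection{The discriminant module of a surface exterior}\label{sub:Exteriors}

Fix $N=X\sm\mathring{D}^4$, a knot $K\subseteq\partial N$, and a basepoint in $S^3\sm K$.
Let $\cA_K:=H_1(S^3\sm K;\La)$ be the Alexander module, on which $\theta$ acts invertibly.
For a genus $g$ $\Z$-surface $\Sigma\subseteq N$ with boundary $K$, write $N_\Sigma$ for the exterior and $M_\Sigma:=H_2(N_\Sigma;\La)$, equipped with the equivariant intersection form.
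We use the following results.

\begin{enumerate}
\item[(T1)] The module $M_\Sigma$ is free and its form is nondegenerate.
Duality identifies $M_\Sigma^\vee$ with $H_2(N_\Sigma,\partial N_\Sigma;\La)$, and
\[M_\Sigma^\vee/M_\Sigma\cong H_1(\partial N_\Sigma;\La)=\cA_K\oplus(\La/\theta)^{\oplus2g}.\]
The surface $\Sigma$ is null-homologous, and $M_\Sigma(1)$ is $H_2(N_\Sigma)$ with its integral intersection form.
See \cite[Lemmas~3.2, 5.1, 5.4, and~5.5, Remark~3.3, and the proof of Lemma~5.10]{CP}.
\item[(T2)] A stabilisation $\Sigma'$ of $\Sigma$ is a $\Z$-surface, and $M_{\Sigma'}=M_\Sigma\oplus\cH$ \cite[Lemma~6.2]{CP}.
\item[(T3)] Two $\Z$-surfaces in $N$ with boundary $K$ become isotopic rel.\ boundary after finitely many stabilisations \cite{BS}, \cite[Theorem~A.1]{CP}.
\item[(T4)] If $\Sigma_0$ and $\Sigma_1$ have the same genus and an isometry $F\colon M_{\Sigma_0}\to M_{\Sigma_1}$ induces the identity on $\cA_K$, then $F$ is induced by a homeomorphism $(N,\Sigma_0)\to(N,\Sigma_1)$ that fixes $\partial N$ pointwise \cite[Theorem~1.3]{CP}.
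\item[(T5)] A homeomorphism of $N$ that fixes $\partial N$ pointwise and acts trivially on $H_2(N)$ is isotopic to the identity rel.\ boundary \cite[Corollary~C]{OP}.
\end{enumerate}

\begin{lemma}\label{lem:Marking}
There is an identification $\cD(M_\Sigma)=H_2(N)\oplus\cA_K$, respecting the decomposition \eqref{eq:DSplits}, with the following properties.
\begin{enumerate}
\item If a homeomorphism $\Phi\colon(N,\Sigma_0)\to(N,\Sigma_1)$ fixes $\partial N$ pointwise and induces the isometry $F$, then $\cD(F)=\Phi_*\oplus\id$.
\item If $\Sigma'$ is a stabilisation of $\Sigma$, then the equality $\cD(M_{\Sigma'})=\cD(M_\Sigma)$ given by {\rm(T2)} is the identity of $H_2(N)\oplus\cA_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=M_\Sigma$.
The subgroup $M^-/\theta M$ of $M/\theta M=H_2(N_\Sigma)$ is the radical of the integral intersection form.
The map $H_2(N_\Sigma)\to H_2(N)$ is onto because $\Sigma$ is null-homologous.
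It preserves intersection numbers and the form of $N$ is nonsingular, so its kernel is this radical.
Thus inclusion induces $M/M^-\cong H_2(N)$.
For the other summand, (T1) gives
\[\theta M^\vee/M^-\cong\theta\,(M^\vee/M)=\cA_K.\]

To establish the two properties, we describe the second isomorphism without reference to a tubular neighbourhood.
Let $\La':=\La[\theta^{-1}]$.
The part $\Sigma\times S^1$ of $\partial N_\Sigma$ is $\La'$-acyclic, and so is its boundary.
Hence
\[M^\vee\otimes_\La\La'=H_2(N\sm\Sigma,S^3\sm K;\La'),\]
and the map $\theta M^\vee\to\cA_K$ is the restriction of the connecting homomorphism, whose target is $H_1(S^3\sm K;\La')=\cA_K$.
Property (1) now follows from naturality.

For (2), the stabilisation takes place in an interior ball $B$ that meets $\Sigma$ in a standard disc.
Let $U:=N\sm(\Sigma\cup\mathring B)$.
The inclusion $U\subseteq N\sm\Sigma$ is a homotopy equivalence, and the inclusion $U\subseteq N\sm\Sigma'$ induces the inclusion of the summand $M_\Sigma$ in (T2).
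Both inclusions are the identity on $S^3\sm K$ and commute with the inclusions into $N$.
So (2) also follows from naturality.
\end{proof}

\begin{proposition}\label{prop:Criterion}
Two $\Z$-surfaces $\Sigma_0,\Sigma_1\subseteq N$ of the same genus with boundary $K$ are isotopic rel.\ boundary if and only if there is an isometry $F\colon M_{\Sigma_0}\to M_{\Sigma_1}$ such that $\cD(F)$ is the identity of $H_2(N)\oplus\cA_K$.
\end{proposition}

\begin{proof}
The final map of an isotopy induces such an $F$, by Lemma~\ref{lem:Marking}(1).
Conversely, by (T4) such an $F$ is induced by a homeomorphism $\Phi$ that fixes $\partial N$ pointwise and takes $\Sigma_0$ to $\Sigma_1$.
Lemma~\ref{lem:Marking}(1) shows that $\Phi$ acts trivially on $H_2(N)$, so (T5) provides the isotopy.
\end{proof}

\subsection{Surfaces with boundary}\label{sub:Boundary}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
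Let $\Sigma_1$ be the genus $g$ surface obtained from a $\Z$-surface of genus $g_\Z(K;N)$ by stabilising.
At least one stabilisation is performed, so by (T2) the form $M_{\Sigma_1}$ has $\cH$ as a summand.
It suffices to show that every genus $g$ $\Z$-surface $\Sigma_0$ with boundary $K$ is isotopic to $\Sigma_1$ rel.\ boundary.

By (T3), the two surfaces become isotopic rel.\ boundary after each is stabilised $n$ times, for some $n$.
By (T2), Lemma~\ref{lem:Marking}(2), and Proposition~\ref{prop:Criterion}, there is an isometry
\[F\colon M_{\Sigma_0}\oplus\cH^{\oplus n}\to M_{\Sigma_1}\oplus\cH^{\oplus n}\]
for which $\cD(F)$ is the identity of $H_2(N)\oplus\cA_K$.
Theorem~\ref{thm:Cancellation} gives an isometry $F'\colon M_{\Sigma_0}\to M_{\Sigma_1}$ with the same property, and Proposition~\ref{prop:Criterion} gives the isotopy.

The last sentence of the theorem follows, since a stabilised $\Z$-surface has genus greater than $g_\Z(K;N)$.
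\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AlexanderOne}]
The knot $K$ bounds a $\Z$-disc in $D^4$ \cite[Theorem~11.7B]{FQ}, and hence in $N\cong D^4\#X$.
So $g_\Z(K;N)=0$, and for $g\geq1$ the result is a case of Theorem~\ref{thm:Main}.

Let $\Sigma_0,\Sigma_1$ be $\Z$-discs with boundary $K$.
Since $\cA_K=0$, the forms $M_{\Sigma_i}$ are nonsingular by (T1).
Therefore $M_{\Sigma_i}^-=\theta M_{\Sigma_i}$, and $\cD(M_{\Sigma_i})=M_{\Sigma_i}(1)=H_2(N)$, with the intersection form $Q_X$.
If $X$ is indefinite or $b_2(X)\leq1$, then both forms are isometric to $Q_X\otimes\La$ by Proposition~\ref{prop:Indefinite}.
Choose an isometry $F\colon M_{\Sigma_0}\to M_{\Sigma_1}$.
Every automorphism of $Q_X$ lifts to an automorphism of $Q_X\otimes\La$, so after composing $F$ with such a lift we have $\cD(F)=\id$.
Proposition~\ref{prop:Criterion} completes the proof of (1).

For (2) we use the realisation theorem \cite[Theorem~1.7]{CPP}.
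When $g=0$ and $\cA_K=0$, it states that every nonsingular form $M$ with $M(1)\cong Q_X$ is isometric to $M_\Sigma$ for some $\Z$-disc $\Sigma\subseteq N$ with boundary $K$.
Equivalent discs have isometric forms, so Proposition~\ref{prop:Definite} yields infinitely many equivalence classes.
\end{proof}

\subsection{Closed surfaces}\label{sub:Closed}

\begin{proof}[Proof of Theorem~\ref{thm:Closed}]
Let $\Sigma\subseteq X$ be a genus $g$ $\Z$-surface.
As in the proof of \cite[Theorem~5.11]{CP}, after an isotopy we may assume that $\Sigma$ and the standard genus $g$ surface meet some $4$-ball in the same unknotted disc.
Removing the interior of this ball leaves two $\Z$-surfaces in $N$ bounded by the unknot.
Under the hypotheses of (1), these are isotopic rel.\ boundary by Theorem~\ref{thm:AlexanderOne}(1).
Extending the isotopy by the identity on the ball unknots $\Sigma$.

For (2), take the discs from the proof of Theorem~\ref{thm:AlexanderOne}(2), with $K$ the unknot, and cap them off with the standard disc in $D^4$.
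This does not change their exteriors.
We obtain infinitely many $\Z$-spheres in $X$ whose exteriors have pairwise non-isometric equivariant intersection forms.
\end{proof}

\begin{thebibliography}{HKMPS}

\bibitem[Bas68]{BassK}
H.~Bass, \emph{Algebraic $K$-theory}, W.~A.~Benjamin, New York, 1968.

\bibitem[Bas73]{BassUnitary}
H.~Bass, \emph{Unitary algebraic $K$-theory}, in: Algebraic $K$-theory III, Lecture Notes in Math.\ 343, Springer, 1973, 57--265.

\bibitem[BS16]{BS}
R.~\.{I}.~Baykur and N.~Sunukjian, \emph{Knotted surfaces in $4$-manifolds and stabilizations}, J.\ Topol.\ 9 (2016), 215--231.

\bibitem[Con26]{Conway}
A.~Conway, \emph{Unknotting orientable surfaces}, arXiv:2609.06544.

\bibitem[CPP]{CPP}
A.~Conway, L.~Piccirillo, and M.~Powell, \emph{$4$-manifolds with boundary and fundamental group $\Z$}, arXiv:2205.12774.

\bibitem[CP23]{CP}
A.~Conway and M.~Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom.\ Topol.\ 27 (2023), 739--821; arXiv:2009.13461.

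\bibitem[Eic52]{Eichler}
M.~Eichler, \emph{Quadratische Formen und orthogonale Gruppen}, Springer, 1952.

\bibitem[Fel16]{Feller}
P.~Feller, \emph{The degree of the Alexander polynomial is an upper bound for the topological slice genus}, Geom.\ Topol.\ 20 (2016), 1763--1771.

\bibitem[FL18]{FL}
P.~Feller and L.~Lewark, \emph{On classical upper bounds for slice genera}, Selecta Math.\ 24 (2018), 4885--4916.

\bibitem[FQ90]{FQ}
M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[FHMT07]{FHMT}
S.~Friedl, I.~Hambleton, P.~Melvin, and P.~Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int.\ Math.\ Res.\ Not.\ (2007); arXiv:math/0611077.

\bibitem[HT97]{HT}
I.~Hambleton and P.~Teichner, \emph{A non-extended hermitian form over $\Z[\Z]$}, Manuscripta Math.\ 93 (1997), 435--442.

\bibitem[HKMPS]{HKMPS}
K.~Hayden, S.~Kim, M.~Miller, J.~Park, and I.~Sundberg, \emph{Seifert surfaces in the $4$-ball}, arXiv:2205.15283.

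\bibitem[HK95]{HK}
J.~Hillman and A.~Kawauchi, \emph{Unknotting orientable surfaces in the $4$-sphere}, J.\ Knot Theory Ramifications 4 (1995), 213--224.

\bibitem[Kaw13]{Kawauchi}
A.~Kawauchi, \emph{Splitting a $4$-manifold with infinite cyclic fundamental group, revised}, J.\ Knot Theory Ramifications 22 (2013).

\bibitem[Kne57]{Kneser}
M.~Kneser, \emph{Klassenzahlen definiter quadratischer Formen}, Arch.\ Math.\ 8 (1957), 241--250.

\bibitem[Lam06]{Lam}
T.~Y.~Lam, \emph{Serre's problem on projective modules}, Springer, 2006.

\bibitem[MH73]{MH}
J.~Milnor and D.~Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[OP]{OP}
P.~Orson and M.~Powell, \emph{Mapping class groups of simply connected $4$-manifolds with boundary}, arXiv:2207.05986.

\bibitem[Ses58]{Seshadri}
C.~S.~Seshadri, \emph{Triviality of vector bundles over the affine space $K^2$}, Proc.\ Nat.\ Acad.\ Sci.\ U.S.A.\ 44 (1958), 456--458.

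\bibitem[SW00]{SW}
R.~Stong and Z.~Wang, \emph{Self-homeomorphisms of $4$-manifolds with fundamental group $\Z$}, Topology Appl.\ 106 (2000), 49--56.

\bibitem[Sun15]{Sunukjian}
N.~Sunukjian, \emph{Surfaces in $4$-manifolds: concordance, isotopy, and surgery}, Int.\ Math.\ Res.\ Not.\ (2015), 7950--7978.

\end{thebibliography}
\end{document}
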